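\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bA}{\mathbf A}
\newcommand{\un}{\mathbf 1}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sg}{\mathsf g}
\newcommand{\sT}{\mathsf T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\sH}{\sigma_{\mathrm H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\free}{\mathrm{free}}
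\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The quantum Hall effect for the Landau Hamiltonian\\ with Gaussian white noise potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the Landau Hamiltonian with magnetic field $B$ and white noise potential $\lambda\xi$ on the whole plane, and prove that it exhibits the integer quantum Hall effect. Its spectrum is the real line. If $\lambda^2<8B/\pi$, then for every large integer $n$ there is an interval of Anderson and dynamical localisation on which the Hall conductance equals $n$. Consecutive intervals are separated by an energy at which wave packets spread at a polynomial rate. If $\lambda^2/B$ is small, this holds for every $n\ge0$.

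For all $\lambda$, we also prove that the density of states converges at high energy to the law predicted by the self-consistent Born approximation. Our plateaus asymptotically fill the gaps of this law, which close exactly at $\lambda^2=8B/\pi$.

\medskip\noindent
{\bf MSC2020 subject classifications}: Primary 82B44, 81V70; Secondary 35J10, 60H25, 46L54.
\end{abstract}

\section{Introduction}

This article is about the random operator
\begin{equation}\label{eq:H}
H=(i\nabla+\bA)^2+\lambda\xi,\qquad \bA(x)=\tfrac B2(-x_2,x_1),
\end{equation}
on $L^2(\R^2)$, where $\xi$ is Gaussian white noise and $\lambda,B>0$. It describes an electron moving in a uniform magnetic field among impurities of vanishing correlation length. Up to a dilation and an affine change of energy, it depends only on $\lambda^2/B$. We set $B=1$ from now on.

\medskip
The unperturbed operator $H_0$ has the infinitely degenerate eigenvalues $2k+1$, $k\ge0$. The accepted explanation of the integer quantum Hall effect is that disorder broadens these Landau levels into bands. The states between the band centres are localised, and this produces plateaus on which the Hall conductance is an integer. Some state in each band must stay delocalised for the integer to change. White noise is the standard disorder in the physical theory. It underlies Wegner's formula for the lowest band \cite{Weg83}, and the self-consistent Born approximation of Ando and Uemura \cite{AU74}, which is expected to become exact in high Landau levels (see the review \cite{DMPZ12}).

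The rigorous theory deals with other potentials. Localisation near the edges of Landau bands was proved for alloy-type potentials in \cite{CH96,Wan97}, and point impurities were treated in \cite{DMP99}. Quantisation of the conductance in the presence of localisation goes back to \cite{BES94,ASS94,AG98}. Germinet, Klein and Schenker \cite{GKS07} proved dynamical delocalisation for bounded alloy-type potentials with disjoint bands. Extensions to weak disorder that fills the gaps are in \cite{GKS09,GKM09}.

White noise presents two obstacles. First, \eqref{eq:H} has to be renormalised. Without magnetic field, this was done in bounded domains in \cite{AC15,Lab19,MvZ22}, among others; for the whole space see \cite{HL26} and the references there. Hsu \cite{Hsu25} constructed \eqref{eq:H} on bounded boxes and found the asymptotics of its lowest eigenvalues. That paper asks how the noise affects the spectrum and how the field affects localisation, and it leaves open the construction on the plane. Second, the perturbation does not become small at high energy. A potential with positive correlation length is averaged out along large cyclotron orbits, whereas white noise broadens all Landau levels by comparable amounts (see \cite{HLW01}). In the range of $\lambda$ treated below, the bands may occupy an arbitrarily large proportion of the energy axis.

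\medskip
We now state our results. Let $\rho\ge0$ be smooth, radial, supported in the unit ball and of integral one. Put $\rho_\eps=\eps^{-2}\rho(\cdot/\eps)$, $\xi_\eps=\rho_\eps*\xi$ and $R_\eps=\rho_\eps*\rho_\eps$. The kernel of $(H_0-\omega)^{-1}$ has the form $e^{i(x-y)\cdot\bA(x)}g_\omega(x-y)$ with $g_\omega$ radial. For $\eps\in(0,1]$ set
\[
H_\eps=H_0+\lambda\xi_\eps+\lambda^2c_\eps,\qquad c_\eps=\int R_\eps\,g_{-1}.
\]
The constant $c_\eps$ differs from the one in \cite{Hsu25} by a convergent quantity. Write $\chi_x$ for the indicator of the unit square centred at $x\in\Z^2$.

\begin{theorem}\label{thm1}
For every $\lambda>0$, the operators $H_\eps$ converge as $\eps\to0$, in probability and in the strong resolvent sense, to a self-adjoint operator $H$ on $L^2(\R^2)$. Almost surely $\spec H=\R$. The density of states measure $\cN(J)=\E\Tr\chi_0\un_J(H)\chi_0$ has a locally bounded density.
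\end{theorem}

Let $P_E=\un_{(-\infty,E]}(H)$, and let $U$ be multiplication by $(x_1+ix_2)/|x|$. Following \cite{BES94,ASS94}, the \emph{Hall conductance}, in units of $e^2/h$, is
\[
\sH(E)=\Tr\,(P_E-UP_EU^*)^3,
\]
whenever $P_E-UP_EU^*$ lies in the third Schatten class. To locate the plateaus, define
\begin{equation}\label{eq:m}
\begin{split}
m(\omega)&=\frac1{2\pi}\sum_{k\ge0}\Big(\frac1{2k+1-\omega}-\frac1{2k+2}\Big)
=\frac14\tan\frac{\pi\omega}2-\frac1{4\pi}\Big(\Psi\Big(\frac{1+\omega}2\Big)+\gamma\Big),\\
E_\lambda(\omega)&=\omega-\lambda^2m(\omega),
\end{split}
\end{equation}
where $\Psi$ is the digamma function and $\gamma$ is Euler's constant. Fix $\vartheta\in(0,1)$ and $\lambda_1>0$ such that
\begin{equation}\label{eq:hyp}
\lambda_1^2<\frac8\pi\cos^2\frac{\pi\vartheta}2 .
\end{equation}
For $\lambda\le\lambda_1$ and $n\ge0$, the function $E_\lambda$ is increasing on $[2n-\vartheta,2n+\vartheta]$. By \eqref{eq:m}, the intervals
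\[
I_n=E_\lambda([2n-\vartheta,2n+\vartheta])
\]
are disjoint and arranged in increasing order. The next two theorems are our main results.

\begin{theorem}[Plateaus]\label{thm2}
Assume \eqref{eq:hyp}. There is $M_0$ such that the following hold whenever $0<\lambda\le\lambda_1$ and $n+1\ge M_0\lambda$.
\begin{enumerate}
\item Almost surely, $H$ has pure point spectrum in $I_n$, with exponentially decaying eigenfunctions.
\item For every $p$, one has $\E\sup_{|f|\le1}\|\la x\ra^pf(H)\un_{I_n}(H)\chi_0\|_2^2<\infty$, the supremum being over Borel functions.
\item For every $E\in I_n$, almost surely $\sH(E)$ is defined and equals $n$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Delocalisation]\label{thm3}
Under the assumptions of Theorem \ref{thm2}, there is a non-random energy $E_c\in[\max I_n,\min I_{n+1}]$ with the following property. For every real $\cX\in C_c^\infty(\R)$ equal to $1$ near $E_c$ and every $p>2$, the moments
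\[
\cM_p(\tau)=\frac1\tau\int_0^\tau\E\|\la x\ra^{p/2}e^{-itH}\cX(H)\chi_0\|_2^2\,dt
\qquad\text{satisfy}\qquad
\limsup_{\tau\to\infty}\frac{\log\cM_p(\tau)}{\log\tau}\ge\frac p2-1 .
\]
\end{theorem}

Every $\lambda^2<8/\pi$ satisfies \eqref{eq:hyp} for some $\vartheta$. For such $\lambda$, the operator therefore has infinitely many plateaus and infinitely many transitions between localisation and delocalisation. If $\lambda\le\min(\lambda_1,1/M_0)$, all $n\ge0$ are covered at once.

The last result explains the constant $8/\pi$. For $\Im\zeta>0$, let $\theta(\zeta)$ be the unique solution in the upper half-plane of the self-consistent Born equation
\begin{equation}\label{eq:scba}
\theta=\zeta+\frac{\lambda^2}4\tan\frac{\pi\theta}2 .
\end{equation}
Set $\nu_\lambda(E)=(\pi\lambda^2)^{-1}\Im\theta(E+i0)$ and $e_n=2n+\frac{\lambda^2}{4\pi}(\log n+\gamma)$.

\begin{theorem}[Density of states]\label{thm4}
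For every $\lambda>0$, the measures $\cN(e_n+\cdot)$ converge vaguely to $\nu_\lambda(E)\,dE$ as $n\to\infty$. If $\lambda^2>8/\pi$, then $\nu_\lambda$ is bounded away from zero. If $\lambda^2<8/\pi$, then up to a null set it vanishes exactly on $[-w_\lambda,w_\lambda]+2\Z$, where
\[
w_\lambda=\theta_\lambda-\frac{\lambda^2}4\tan\frac{\pi\theta_\lambda}2,\qquad
\cos^2\frac{\pi\theta_\lambda}2=\frac{\pi\lambda^2}8,\quad \theta_\lambda\in(0,1).
\]
\end{theorem}

\begin{remark}
Letting $\vartheta\uparrow\theta_\lambda$, we see that Theorem \ref{thm2} covers $e_n+J$ for every compact $J\subset(-w_\lambda,w_\lambda)$ and all large $n$. Because of the logarithm in $e_n$, this set drifts arbitrarily far from the $n$-th gap of $H_0$. The threshold $8/\pi$ is sharp for the gaps of $\nu_\lambda$. We do not claim that the Hall effect disappears beyond it; see Section \ref{sec:open}.
\end{remark}

Let us describe the proof. We use the exponential transformation of \cite{HL15} at the level of forms, as in \cite{MvZ22}. It turns $H$ into a divergence-form operator with continuous coefficients. All local estimates are then gauge invariant, so the growth of $\bA$ plays no role.

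The main step is to show that, with very high probability, a large box carries no bulk state with energy in $I_n$. If $E=E_\lambda(\omega)$, $V=\lambda\xi_\eps$ and $G=(H_0-\omega)^{-1}$, then up to a small error
\begin{equation}\label{eq:idea}
H_\eps-E\approx G^{-1}+V+\E[VGV].
\end{equation}
In other words, the counterterm and the energy shift together make up the Born self-energy. If the Gaussian variables in $V$ are replaced by free semicircular ones, the right-hand side factorises exactly, and both outer factors are invertible when $\lambda^2m'(\omega)<1$. This is where \eqref{eq:hyp} comes from. The factorisation is a Fock space computation in the spirit of \cite{Haa97,Leh99}. We justify the replacement with the intrinsic freeness theorem of Bandeira, Boedihardjo and van Handel \cite{BBvH23}. Two facts make it applicable. After a suitable weighting, the ultraviolet cutoff costs only a logarithm. Moreover, high Landau levels have small form factors, except at long wavelengths, where the noise itself is small. For the lattice Anderson model at weak coupling, matrix concentration and self-consistent equations were combined in \cite{BDH25}.

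From this estimate we derive localisation by the multiscale analysis of \cite{FS83,vDK89}, and delocalisation from the jump of $\sH$, following the strategy of \cite{BES94,GKS07}. The published versions do not cover distributional potentials, so we give the arguments in full.

Section \ref{sec:constr} proves Theorem \ref{thm1}. Section \ref{sec:plateaus} reduces Theorems \ref{thm2} and \ref{thm3} to a local estimate, Theorem \ref{thm5}. Section \ref{sec:free} proves this estimate and Theorem \ref{thm4}. Section \ref{sec:open} lists open questions.

\subsubsection*{Notations}
\begin{itemize}
\item $D=i\nabla+\bA$ and $\|w\|_D=\|Dw\|+\|w\|$. The norm of $L^2(O)$ is $\|\cdot\|_O$, and $\|\cdot\|_p$ is the Schatten norm. Inner products are linear in the first argument.
\item For lattice points, $|x|$ is the maximum norm. We write $\la x\ra=(1+x_1^2+x_2^2)^{1/2}$. A \emph{box} is a set $\Lambda_L(x)=x+(-L-\frac12,L+\frac12)^2$ with $x\in\Z^2$ and $L\ge0$ an integer.
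\item Always $\lambda\le\lambda_1$, where $\lambda_1$ is arbitrary in Section \ref{sec:constr}. Constants $C,c$ may depend on $\rho$, $\lambda_1$ and $\vartheta$, but not on $\lambda$, $n$ or $\eps$.
\item The large parameter is $M=(n+1)/\lambda$, and $L_0=\lceil M^{100}\rceil$. Note that $n+1\le CM$ and $\lambda^{-1}\le M$. An event has \emph{overwhelming probability} if its complement has probability at most $C_qM^{-q}$ for every $q$.
\end{itemize}

\section{Construction of $H$ on the plane}\label{sec:constr}

\subsection{The quadratic form}

Let $K$ be radial, supported in the unit ball, smooth away from $0$, and equal to $-\frac1{2\pi}\log|x|$ near $0$. Then $-\Delta K=\delta+F$ with $F\in C_c^\infty$ and $\int F=-1$. Set
\begin{gather*}
h_\eps=\lambda K*\xi_\eps,\qquad Z_\eps=\lambda^2c_\eps-|\nabla h_\eps|^2,\\
Y_\eps=-\nabla K*(e^{-2h_\eps}Z_\eps),\qquad Y'_\eps=-F*(e^{-2h_\eps}Z_\eps)-\lambda e^{-2h_\eps}F*\xi_\eps .
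\end{gather*}
These satisfy $\nabla\cdot Y_\eps+Y_\eps'=e^{-2h_\eps}(\lambda\xi_\eps+\lambda^2c_\eps+\Delta h_\eps-|\nabla h_\eps|^2)$. Integration by parts then gives $\la H_\eps u,u'\ra=\fa_\eps(e^{h_\eps}u,e^{h_\eps}u')$ for $u,u'\in C_c^\infty$, where
\[
\fa_\eps(v,w)=\int e^{-2h_\eps}Dv\cdot\overline{Dw}-Y_\eps\cdot\nabla(v\bar w)+Y'_\eps\,v\bar w .
\]

We use the following standard fact (\cite[Section 1]{HL15}; see \cite[Section 2]{DM19} for the rate). On bounded sets, $K*\xi_\eps$ converges in $\mathcal C^{3/4}$ and $|\nabla K*\xi_\eps|^2-\E|\nabla K*\xi_\eps|^2$ converges in $\mathcal C^{-1/4}$, both with error $O(\eps^{1/8})$ in every $L^p(\P)$. The expectation here equals $\int R_\eps(K+K*F)$. Since $g_{-1}-K$ is Lipschitz near $0$, it differs from $c_\eps$ by a constant plus $O(\eps)$.

The product is continuous from $\mathcal C^{3/4}\times\mathcal C^{-1/4}$ to $\mathcal C^{-1/4}$, and convolution with $\nabla K$ gains one derivative. Hence $h_\eps,Y_\eps,Y'_\eps$ converge locally uniformly to stationary continuous fields $h,Y,Y'$, which define a form $\fa$. These fields are continuous in $\lambda$, and their values at $x$ depend only on the noise within distance $3$ of $x$. Together with Fernique's theorem, this gives
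\begin{equation}\label{eq:noise}
\begin{gathered}
\Theta_x:=2+\sup_{\Lambda_2(x)}\big(e^{2|h|}+|Y|+|Y'|\big)=O(1),\\
\sup_{\Lambda_2(x)}\big(|h-h_\eps|+|Y-Y_\eps|+|Y'-Y'_\eps|\big)=O(\eps^{1/8})
\end{gathered}
\qquad\text{in every }L^p(\P).
\end{equation}
The first bound also holds for the mollified fields, uniformly in $\eps$.

Given an open set $O$, we say that $Hu=f$ \emph{in} $O$ if $e^hu\in H^1_{\rm loc}(O)$ and $\fa(e^hu,w)=\la f,e^{-h}w\ra$ for all $w\in H^1$ with compact support in $O$. The operator $H$ is defined on all $u\in L^2(\R^2)$ such that $Hu=f$ in $\R^2$ for some $f\in L^2(\R^2)$. With $\fa_\eps$ in place of $\fa$, this is the usual maximal realisation of $H_\eps$.

Since $|\nabla(v\bar w)|\le|Dv||w|+|v||Dw|$, the integrand of $\fa(v,v)$ on $\Lambda_2(x)$ is at least
\begin{equation}\label{eq:coercive}
\tfrac12e^{-2h}|Dv|^2-\Theta_x^C|v|^2 .
\end{equation}
So for a box $\Lambda$, the form $u\mapsto\fa(e^hu,e^hu)$ is closed on $e^{-h}H^1_0(\Lambda)$. It defines the Dirichlet operator $H_\Lambda$, which has compact resolvent.

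\subsection{Local estimates and self-adjointness}

\begin{lemma}\label{lem:local}
Let $z=E+i\eta$ and $v=e^hu$.
\begin{enumerate}
\item If $(H-z)u=f$ in $\Lambda_2(x)$, then
\begin{equation}\label{eq:cacc}
\|\chi_xDv\|+|\eta|\,\|\chi_xu\|\le\Theta_x^C(1+|E|)\big(\|u\|_{\Lambda_2(x)}+\|f\|_{\Lambda_2(x)}\big).
\end{equation}
\item If $(H-z)u=0$ in $\Lambda=\Lambda_r(x)$ with $r\ge10$, then
\begin{equation}\label{eq:poisson}
\|\chi_xu\|\le r(1+|E|)^2\Big(1+\frac1{\dist(E,\spec H_\Lambda)}\Big)\max_{y\in\Lambda}\Theta_y^C\max_{r-5\le|y-x|\le r}\|\chi_yu\| .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi$ be a smooth cutoff supported in $\Lambda_2(x)$. Testing with $w=\varphi^2v$ gives
\begin{equation}\label{eq:cacc0}
\begin{split}
\tfrac12\|\varphi e^{-h}Dv\|^2&\le\Re\la Hu,\varphi^2u\ra+\Theta_x^C\|u\|^2_{\operatorname{supp}\varphi},\\
|\Im\la Hu,\varphi^2u\ra|&\le\Theta_x^C\|Dv\|_{\operatorname{supp}\varphi}\|\varphi u\| .
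\end{split}
\end{equation}
Use the first line with $\varphi=1$ on $\Lambda_1(x)$. Use the second with $\varphi$ supported in $\Lambda_1(x)$ and equal to $1$ on $\Lambda_0(x)$. This proves \eqref{eq:cacc}.

Next, for real $\varphi\in C_c^\infty$ and $v'=e^hu'$, the terms containing $Y$ and $Y'$ cancel in
\begin{equation}\label{eq:leibniz}
\la\varphi u,Hu'\ra-\la Hu,\varphi u'\ra=\fa(\varphi v,v')-\fa(v,\varphi v')=i\int e^{-2h}\nabla\varphi\cdot\big(v\,\overline{Dv'}+\bar v'Dv\big).
\end{equation}
Take $u'=(H_\Lambda-\bar z)^{-1}\chi_xu$, and take $\varphi$ supported in $\Lambda_{r-3}(x)$ and equal to $1$ on $\Lambda_{r-4}(x)$. The left-hand side is $\|\chi_xu\|^2$. Bounding the right-hand side by \eqref{eq:cacc} gives \eqref{eq:poisson}.
\end{proof}

\begin{proposition}\label{prop:sa}
Almost surely, $H$ and $H_\eps$ are self-adjoint. In the strong resolvent sense, $H_\eps\to H$ in probability, $H$ is continuous in $\lambda\ge0$, and $H_\Lambda\to H$ along every sequence of boxes exhausting $\R^2$.
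\end{proposition}

\begin{proof}
By \eqref{eq:noise} and the Borel--Cantelli lemma, $\Theta_x$ grows more slowly than any power of $|x|$. Apply \eqref{eq:leibniz} to $u,u'$ in the domain of $H$, with a cutoff at distance $R$ such that $|\nabla\varphi|\le C/R$. By \eqref{eq:cacc}, the right-hand side tends to $0$ as $R\to\infty$. So $H$ is symmetric.

For $z\notin\R$ and $f\in L^2$, the functions $u_\Lambda=(H_\Lambda-z)^{-1}\un_\Lambda f$ are bounded in $L^2$. By \eqref{eq:cacc}, the functions $e^hu_\Lambda$ are bounded in $H^1_{\rm loc}$. Every weak limit point solves $(H-z)u=f$. Hence $H$ is self-adjoint and $u_\Lambda\rightharpoonup(H-z)^{-1}f$. The convergence is strong because $\Im z\,\|u_\Lambda\|^2=\Im\la u_\Lambda,f\ra$.

The same proof applies to $H_\eps$. The same compactness argument gives strong resolvent convergence whenever the coefficients converge locally uniformly, on the plane or on a fixed box. This yields the remaining claims.
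\end{proof}

In particular, $H_\Lambda$ is the operator of \cite{Hsu25} up to an additive constant. Magnetic translations commute with $D$, so $H$ is an ergodic covariant family.

\subsection{Wegner estimate}

Let $\varphi\in C_c^\infty$ be real and non-zero. Write $\xi=\xi'+\sg\varphi$, where the Gaussian variable $\sg=\xi(\varphi)/\|\varphi\|^2$ is independent of $\xi'$. The operator $H_\eps-\lambda\sg\rho_\eps*\varphi$ is a function of $\xi'$. Letting $\eps\to0$, we find that
\begin{equation}\label{eq:shift}
H-\lambda\sg\varphi\quad\text{and}\quad H_\Lambda-\lambda\sg\varphi\quad\text{are functions of }\xi'.
\end{equation}
The first part of the next lemma adapts the method of \cite{CH94,FHLM97}.

\begin{lemma}\label{lem:wegner}
Let $J\subset(-\infty,E]$ be a bounded interval. For $\lambda>0$ and every box $\Lambda$,
\begin{equation}\label{eq:wegner}
|\Lambda|^{-1}\,\E\Tr\un_J(H_\Lambda)+\cN(J)\le C\lambda^{-1}(1+|E|)^2|J| .
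\end{equation}
Uniformly in $\lambda\in[0,\lambda_1]$, one has $\cN((-\infty,-R])\to0$ as $R\to\infty$, and $\ft_x:=\Tr\chi_xP_E\chi_x$ is $O(1+|E|)$ in every $L^p(\P)$. If $(\psi_i)$ is an orthonormal basis of the range of $\un_J(H)$, then
\begin{equation}\label{eq:gradtrace}
\sum_i\|\chi_xD(e^h\psi_i)\|^2\le\Theta_x^C(1+|E|)\sum_{|y-x|\le1}\ft_y .
\end{equation}
\end{lemma}

\begin{proof}
Restrict the integral defining $\fa$ to the cell $\Lambda_0(x)$, and let $H_x^\square$ be the associated operator with form domain $e^{-h}H^1(\Lambda_0(x))$. By \eqref{eq:coercive}, its eigenvalues satisfy $\mu_j\ge\Theta_x^{-C}j-\Theta_x^C$. The function $f(s)=(E+1-s)_+$ is convex. Jensen's inequality, applied to the spectral measure of $\bigoplus_xH_x^\square$ in each eigenfunction of $H_\Lambda$, gives
\begin{equation}\label{eq:jensen}
\Tr\un_J(H_\Lambda)\le\sum_{x\in\Lambda}\Tr\big(\un_J(H_\Lambda)f(H_x^\square)\big).
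\end{equation}

Fix $x$ and take $\varphi\ge0$ equal to $1$ on $\Lambda_4(x)$. Adding $t\varphi$ to the noise changes $h$ by a constant on $\Lambda_1(x)$, leaves $Z$ unchanged there, and lowers $F*\xi$ by $t$. So it adds $\lambda t$ to $H_x^\square$. Consequently, the eigenfunctions $\phi_j$ of $H_x^\square$ and the numbers $\mu'_j=\mu_j-\lambda\sg$ are functions of $\xi'$.

Spectral averaging \cite[Section 4]{CH94} states that $\int\la\un_J(A+t\varphi)\varphi^{1/2}\phi,\varphi^{1/2}\phi\ra\,dt\le|J|\,\|\phi\|^2$ for every self-adjoint $A$. The density of $\lambda\sg$ is at most $C\lambda^{-1}e^{-ct^2}$. By \eqref{eq:shift}, the conditional expectation given $\xi'$ of the $x$-th term of \eqref{eq:jensen} is therefore at most
\[
C\lambda^{-1}|J|\sum_j\sup_te^{-ct^2}f(\mu_j'+t)\le C\lambda^{-1}|J|\,\Theta_x^C(1+|E|+|\sg|)^2 .
\]
This proves \eqref{eq:wegner} for $H_\Lambda$.

For open $J$, Proposition \ref{prop:sa}, Fatou's lemma and stationarity give $\cN(J)\le\liminf_{\Lambda\uparrow\R^2}|\Lambda|^{-1}\E\Tr\un_J(H_\Lambda)$. This proves the rest of \eqref{eq:wegner}. Since \eqref{eq:jensen} also holds for half-lines, we get $\cN((-\infty,E))\le\E\Tr f(H_x^\square)$. The right-hand side is finite and tends to $0$ as $E\to-\infty$, uniformly in $\lambda$.

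To obtain \eqref{eq:gradtrace}, sum the first line of \eqref{eq:cacc0} over $u=\psi_i$ and use $H\un_J(H)\le E\un_J(H)$. For $R\ge1$, the Neumann realisation of $D^2$ on a cell has at most $CR$ eigenvalues below $R$. Expand $\chi_xe^h\psi_i$ in its eigenfunctions. Use Bessel's inequality for the low modes and \eqref{eq:gradtrace} for the others, and let $J\uparrow(-\infty,E]$. This gives
\[
\ft_x\le\Theta_x^CR+R^{-1}\Theta_x^C(1+|E|)\sum_{|y-x|\le1}\ft_y .
\]
A suitable choice of $R$ yields $\ft_x\le\Theta_x^C(1+|E|)+\frac1{18}\sum_{|y-x|\le1}\ft_y$. Since $\E\ft_y<\infty$, we may iterate indefinitely. Minkowski's inequality then gives the $L^p$ bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Only the spectrum remains to be identified. By ergodicity it is a non-random set $\Sigma\ne\emptyset$. By \eqref{eq:shift}, for $s\in\R$ the laws of $H+s\varphi$ and $H$ are equivalent, so $\spec(H+s\varphi)=\Sigma$ almost surely. Let $\varphi\uparrow1$. The spectrum cannot expand in a strong resolvent limit, so $\Sigma+s\subset\Sigma$. Hence $\Sigma=\R$.
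\end{proof}

By \eqref{eq:wegner}, when $\lambda>0$ a fixed energy is almost surely not an eigenvalue. We record one more continuity property.

\begin{lemma}\label{lem:cont}
Let $(\lambda^{(j)},E^{(j)})\to(\lambda,E)$, where $\lambda\ge0$ and $E$ is almost surely not an eigenvalue of $H$. Then the corresponding Fermi projections satisfy $\|\chi_0(P^{(j)}-P_E)\|\to0$ in probability.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:wegner}, it suffices to treat the spectral projections $Q_j$ and $Q$ onto $(-R,E^{(j)}]$ and $(-R,E]$, for fixed large $R$. By Proposition \ref{prop:sa}, $Q_j\to Q$ strongly. Thus $(Q_j-Q)u_j\rightharpoonup0$ for any unit vectors $u_j$. By \eqref{eq:cacc} and Rellich's theorem, the sequence $\chi_0(Q_j-Q)u_j$ is relatively compact. It therefore tends to $0$ in norm.
\end{proof}

\section{Plateaus and delocalisation}\label{sec:plateaus}

In this section we assume \eqref{eq:hyp}. Note that $|I_n|\le2$ and that $|E|\le C(n+1)$ on $I_n$. Theorems \ref{thm2} and \ref{thm3} will follow from the next estimate, which is proved in Section \ref{sec:proof5}.

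\begin{theorem}\label{thm5}
For every $q\ge1$ there is $C$ such that the following holds for $M\ge C$. Put
\[
\Gamma=C(1+\lambda^2\log M),\qquad \mu=(C\Gamma\sqrt{n+1})^{-1},\qquad\Lambda=\Lambda_{L_0}(0).
\]
Let $E\in I_n$. With overwhelming probability, uniformly in $E$, all $\eta\in\R$ and $u,f\in L^2(\Lambda)$ such that $(H-E-i\eta)u=f$ in $\Lambda$ satisfy
\[
\|\chi_0u\|\le C\Gamma\|e^{-\mu\la x\ra}f\|_\Lambda+L_0^{-q}\big(\|u\|_\Lambda+\|f\|_\Lambda\big).
\]
\end{theorem}

We use it with $q=10^4+2$, and we take $M_0$ large.

\subsection{Multiscale analysis}

Set $L_{k+1}=L_k^2$, $s_0=10^4\log L_0$, $s_{k+1}=s_k(L_k-700)$ and $b_k=100\,(3/2)^k$. Then
\begin{equation}\label{eq:sk}
s_k\ge\frac{s_0}{2L_0}L_k\ge5000\cdot3^k\log L_0 .
\end{equation}
Call $x\in\Z^2$ \emph{$(k,E)$-good} if, for every $\eta\in\R$, every square-integrable solution of $(H-E-i\eta)u=0$ in $\Lambda_{L_k}(x)$ satisfies
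\[
\|\chi_xu\|\le e^{-s_k}\max_{|y-x|\le L_k}\|\chi_yu\| .
\]
Otherwise call it \emph{bad}. This depends only on the noise in $\Lambda_{L_k+3}(x)$. The events below are projections of Borel sets, hence measurable for the completed $\sigma$-algebras.

\begin{proposition}\label{prop:msa}
If $M\ge M_0$ and $|x-x'|>3L_k$, then
\[
\P\big(x\text{ and }x'\text{ are both $(k,E)$-bad for some }E\in I_n\big)\le L_k^{-b_k}.
\]
\end{proposition}

\begin{proof}
For $k=0$, apply Theorem \ref{thm5} at each point $E'$ of an $L_0^{-q}$-net of $I_n$, with $f=(E-E')u$. With overwhelming probability, $x$ is $(0,E)$-good for all $E\in I_n$.

Assume the claim for $k$, and write $\ell=L_k$, $L=L_{k+1}$, $s=s_k$. Let $|x-x'|>3L$. We exclude three events.
\begin{enumerate}
\item[(a)] One of $\Lambda_L(x)$, $\Lambda_L(x')$ contains eight sites, at mutual distances larger than $3\ell$, that are $(k,E)$-bad for a common $E\in I_n$. Grouping them into four independent pairs bounds the probability by $2(2L+1)^{16}\ell^{-4b_k}\le L^{17-2b_k}$.
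\item[(b)] One has $\Theta_y^C>e^{s/8}$ for some $y$ in these two boxes, with $C$ as in \eqref{eq:poisson}. The probability is $O(L^2e^{-s/8})$.
\item[(c)] Some box inside $\Lambda_L(x)$ and some box inside $\Lambda_L(x')$ have Dirichlet eigenvalues in $I_n+[-1,1]$ that are within $2e^{-s/4}$ of each other. There are $O(L^6)$ pairs of boxes. By independence and \eqref{eq:wegner}, the probability is at most $CL^6(M^3L^2)^2e^{-s/4}$.
\end{enumerate}
By \eqref{eq:sk}, $e^{-s/8}\le L^{-3b_k}$. So the three probabilities add up to less than $L^{-b_{k+1}}$.

Suppose that none of these events occurs, and let $E\in I_n$. By (c), in one of the two large boxes every sub-box has its spectrum at distance at least $e^{-s/4}$ from $E$. We take the centre of this large box as origin and show that it is $(k+1,E)$-good. Let $u$ be a solution in $\Lambda_L(0)$, and put $u_y=\|\chi_yu\|$.

By (a), the bad sites lie in at most seven sets of diameter at most $6\ell$. Let $|y|\le L-81\ell$. One of the eight shells $\{r-5\le|\cdot-y|\le r\}$, with $r=10\ell,20\ell,\dots,80\ell$, contains only good sites. For this $r$, the prefactor in \eqref{eq:poisson} is at most $e^{s/2}$. Hence
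\[
u_y\le e^{-s/2}\max_{|y'-y|\le81\ell}u_{y'} .
\]
It follows that for $r\le L$, the maximum $u^*(r)=\max_{|y|\le r}u_y$ is attained in the layer $r-81\ell<|y|\le r$. If this layer has no bad site and $r\le L-\ell$, then $u^*(r)\le e^{-s}u^*(r+\ell)$. Among $r=0,\ell,\dots,L-\ell$, at most $700$ layers contain a bad site, and for those we use $u^*(r)\le u^*(r+\ell)$. Thus $u_0\le e^{-s(\ell-700)}u^*(L)$, as required.
\end{proof}

\subsection{Localisation}

\begin{proof}[Proof of Theorem \ref{thm2}, items 1 and 2]
Let $3L_k<|a|\le3L_{k+1}$. Work on the event that, for each $E\in I_n$, some $x=x(E)\in\{0,a\}$ is $(k,E)$-good. With $\Lambda=\Lambda_{L_k}(x)$, there is then a finite random $C_E$ such that
\[
\|\chi_xu\|\le2e^{-s_k}\|u\|_\Lambda+C_E\|(H-E)u\|_\Lambda
\]
on the domain of $H$. Otherwise, \eqref{eq:cacc} and Rellich's theorem would produce a solution in $\Lambda$ with $\|\chi_xu\|=1$ and $\|u\|_\Lambda\le e^{s_k}/2$, contradicting goodness.

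Apply this inequality to an orthonormal basis of the range of $\un_J(H)$. For all Borel sets $J$ in a small neighbourhood of $E$, we get $\|\chi_x\un_J(H)\|_2\le3e^{-s_k}\|\un_\Lambda\un_J(H)\|_2$. By compactness, $I_n$ has a finite partition into such sets $J_i$. By the Cauchy--Schwarz inequality,
\[
\begin{split}
\Delta_a:=\sup_{|f|\le1}\|\chi_af(H)\un_{I_n}(H)\chi_0\|&\le\sum_i\|\chi_a\un_{J_i}(H)\|_2\|\chi_0\un_{J_i}(H)\|_2\\
&\le3e^{-s_k}\|\un_{\Lambda_{L_k}(a)}\un_{I_n}(H)\|_2\,\|\un_{\Lambda_{L_k}(0)}\un_{I_n}(H)\|_2 .
\end{split}
\]
Since $\Delta_a\le1$ always, $\E\Delta_a\le L_k^{-b_k}+CL_k^2e^{-s_k}\cN(I_n)$. This decays faster than any power of $|a|$. Now use $\|\cdot\|_2^2\le\|\cdot\|\,\|\cdot\|_1$. The squared Hilbert--Schmidt norm of the same operator is at most $\Delta_a(\ft_a\ft_0)^{1/2}$, with $\ft_x$ taken at the energy $\max I_n$. Lemma \ref{lem:wegner} then gives item 2. By the RAGE theorem, item 2 implies that the spectrum in $I_n$ is pure point.

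By Proposition \ref{prop:msa} and the Borel--Cantelli lemma, the following holds almost surely for every $x$ and all large $k$. If $E\in I_n$ and $x$ is $(k,E)$-bad, then every $y$ with $3L_k<|y-x|\le9L_{k+1}$ is $(k,E)$-good. Let $u$ be a normalised eigenfunction with eigenvalue $E\in I_n$, and choose $x$ with $\chi_xu\ne0$. Then $x$ is $(k,E)$-bad for all large $k$. If $6L_k<|y-x|\le6L_{k+1}$, we can iterate goodness $\lfloor|y-x|/(2L_k)\rfloor$ times starting from $y$. By \eqref{eq:sk}, this gives $\|\chi_yu\|\le\exp(-s_0|y-x|/(6L_0))$.
\end{proof}

\subsection{The Hall conductance}

We recall two facts from \cite{ASS94}. If $P$ is an orthogonal projection with $\|[U,P]\|_3<\infty$, then $PUP$ is Fredholm on the range of $P$, and $\Tr(P-UPU^*)^3$ is minus its index. For the projection onto the first $n$ Landau levels, this integer is $n$. The next lemma is a variant of the stability results in \cite{BES94,AG98}.

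\begin{lemma}\label{lem:index}
Let $P^{(j)}$, $j\le\infty$, be covariant random projections. Suppose that for some $r>2$,
\begin{equation}\label{eq:sobolev}
\sup_j\sum_a\la a\ra^r\,\E\|\chi_aP^{(j)}\chi_0\|_2^2<\infty .
\end{equation}
Then each $\Tr(P^{(j)}-UP^{(j)}U^*)^3$ is almost surely defined and equal to a non-random integer. If moreover $\|\chi_0(P^{(j)}-P^{(\infty)})\|\to0$ in probability, this integer is the same for $j=\infty$ and for all large $j$.
\end{lemma}

\begin{proof}
Let $P$ be one of the projections and $m_a=\E\|\chi_aP\chi_0\|_2^2$. Subtracting a constant from $U$ shows that
\[
\|\chi_{x+a}[U,P]\chi_x\|_p\le C\la a\ra\la x\ra^{-1}\|\chi_{x+a}P\chi_x\|_p .
\]
Fix $R\ge2$ and put $r_a=\max(\la a\ra,R)^{12}$. We split these blocks into three groups.

For fixed $a$, the blocks have orthogonal domains and orthogonal ranges, and $\E\|\chi_aP\chi_0\|_3^3\le m_a\le C$. So the sum of the blocks with $|x|>r_a$ has expected $\|\cdot\|_3$ norm at most $C\sum_a\la a\ra r_a^{-1/3}\le C/R$. The sum of the blocks with $|x|\le r_a$ and $\la a\ra>R$ has expected squared $\|\cdot\|_2$ norm at most $C\sum_{\la a\ra>R}m_a\la a\ra^2\log\la a\ra$. Both bounds tend to $0$ as $R\to\infty$, uniformly in $j$. Only finitely many blocks remain. Hence $\|[U,P]\|_3<\infty$ almost surely.

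Translating the noise amounts to replacing $U$ by a translate $U'$. The function $U-U'$ vanishes at infinity and each $\chi_xP$ is compact, so $(U-U')P$ is compact. The index is therefore translation invariant, and thus non-random.

Finally, $\|\cdot\|_3^3\le\|\cdot\|\,\|\cdot\|_2^2$ shows that each of the finitely many remaining blocks converges in probability in $\|\cdot\|_3$. So $[U,P^{(j)}]\to[U,P^{(\infty)}]$ in the same sense, and the integers converge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}, item 3]
Fix $n$. We claim that, uniformly in $E\in I_n$ and in $0<\lambda\le\min(\lambda_1,(n+1)/M_0)$,
\begin{equation}\label{eq:fermi}
\E\|\chi_aP_E\chi_0\|\le C_n\la a\ra^{-12}.
\end{equation}
Let $|a|\ge3$, $A=\max(|a|,L_0)$ and $\eta_0=A^{-100}$. With the integral understood as a symmetric strong limit,
\[
P_E=\frac12-\frac1{2\pi}\int_{|\eta|>\eta_0}(H-E-i\eta)^{-1}d\eta-\frac1\pi\arctan\frac{\eta_0}{H-E}.
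\]
By \eqref{eq:wegner}, the last term contributes at most $\sqrt{\eta_0}+C_n(\lambda^{-1}\sqrt{\eta_0})^{1/2}\le C_nA^{-24}$ to \eqref{eq:fermi}.

Put $\phi(\eta)=\|\chi_a(H-E-i\eta)^{-1}\chi_0\|$. By \eqref{eq:cacc}, $\phi(\eta)\le C_n\Theta_a^C\eta^{-2}$. So the region $|\eta|>|a|^{12}$ contributes $C_n|a|^{-12}$. For $\eta_0<|\eta|\le|a|^{12}$ there are two cases.
\begin{itemize}
\item Let $3L_k<|a|\le3L_{k+1}$. Outside an event of probability $L_k^{-100}$, one of the sites $0,a$ is $(k,E)$-good. Applying goodness to the resolvent or to its adjoint gives $\phi(\eta)\le e^{-s_k}/|\eta|$.
\item Let $|a|\le3L_0$. Apply Theorem \ref{thm5} in the box centred at $a$. For fixed $n$, both $\Gamma$ and $\mu^{-1}$ are bounded uniformly in $\lambda$. With overwhelming probability, $\phi(\eta)\le C_ne^{-c_n|a|}+L_0^{-q}(1+|\eta|^{-1})$.
\end{itemize}
In both cases the integral is at most $C_n|a|^{-12}$. On the exceptional events we use $\|P_E\|\le1$. This proves \eqref{eq:fermi}.

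As in the proof of item 2, we deduce $\E\|\chi_aP_E\chi_0\|_2^2\le C_n\la a\ra^{-6}$. Hence \eqref{eq:sobolev} holds with $r=3$, uniformly in $E$ and $\lambda$. It also holds for $\lambda=0$, since the Landau projections have Gaussian decay.

Now write $E=E_\lambda(\omega)$ with $|\omega-2n|\le\vartheta$, and follow the path $(\lambda',E_{\lambda'}(\omega))$ for $\lambda'\in[0,\lambda]$. The condition $M\ge M_0$ holds along the path. By Lemmas \ref{lem:cont} and \ref{lem:index}, the Hall conductance is locally constant on it. At $\lambda'=0$ it equals $n$.
\end{proof}

\subsection{Transport}

\begin{proof}[Proof of Theorem \ref{thm3}]
For bounded $f$, define the seminorms $[f]_r^2=\sum_a\la a\ra^r\E\|\chi_af(H)\chi_0\|_2^2$. Then $[f]_0^2=\int|f|^2d\cN$, and $[\bar f]_r=[f]_r$ by covariance. Call $E$ \emph{regular} if, for some $r>2$, the quantity $[\un_{(-\infty,E']}]_r$ is bounded for $E'$ near $E$.

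By Lemmas \ref{lem:cont} and \ref{lem:index}, $\sH$ is locally constant on the open set of regular energies. This set contains the interiors of $I_n$ and $I_{n+1}$, on which $\sH$ takes different values. So there is a smallest non-regular energy $E_c\ge\max I_n$, and $E_c\le\min I_{n+1}$.

Suppose that, for some $\cX$ and $p$ as in the statement, $\cM_p(\tau)\le C\tau^\beta$ for all $\tau\ge1$ with $\beta<p/2-1$. Choose a regular energy $E_1<E_c$ such that $\cX=1$ near $[E_1,E_c]$. For $E'$ near $E_c$, take the Littlewood--Paley decomposition of $\un_{(E_1,E']}$ and multiply it by $\cX$. This gives
\[
\un_{(E_1,E']}=\sum_{j\ge0}f_j,\qquad f_j(s)=\cX(s)\int_{|t|\le2^{j+1}}\kappa_j(t)e^{-its}dt,\qquad|\kappa_j|\le C2^{-j},
\]
with convergence in $[\,\cdot\,]_0$. Minkowski's inequality gives $[f_j]_p^2\le C\cM_p(2^{j+1})\le C2^{\beta j}$. Plancherel's identity and \eqref{eq:wegner} give $[f_j]_0^2\le C2^{-j}$. Here the constants may depend on $\lambda$ and $\cX$, but not on $E'$. By H\"older's inequality,
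\[
[f_j]_r^2\le C\,2^{j((1+\beta)r/p-1)} .
\]
The exponent is negative when $r>2$ is close to $2$. So $[\un_{(E_1,E']}]_r$ is bounded uniformly in $E'$. Since $E_1$ is regular, $E_c$ is regular too, which is a contradiction.
\end{proof}

\section{Comparison with a free model}\label{sec:free}

To treat Theorems \ref{thm4} and \ref{thm5} together, we allow complex $\omega$. Fix $\lambda_1$ and a compact set $\mathcal K\subset\C\setminus(2\Z+1)$ such that
\begin{equation}\label{eq:stab}
\varrho:=\sup_{\theta\in\mathcal K}\frac{\lambda_1^2}{2\pi}\sum_{k\in\Z}\frac1{|2k+1-\theta|^2}<1 .
\end{equation}
For real $\theta$ the sum equals $\frac{\pi^2}4\cos^{-2}\frac{\pi\theta}2$. So for $\mathcal K=[-\vartheta,\vartheta]$, condition \eqref{eq:stab} is exactly \eqref{eq:hyp}.

Let $\omega=2n+\theta$ with $\theta\in\mathcal K$, let $G=(H_0-\omega)^{-1}$, and let $\Pi_k$ be the projection onto the $k$-th Landau level. Our weight is
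\[
\sT=\sum_kd_k\Pi_k,\qquad d_k=1+|k-n|\asymp|2k+1-\omega| .
\]
It satisfies $\|w\|_D\le C\sqrt{n+1}\,\|\sT^{1/2}w\|$. In this section $M$ is large, and constants may depend on $\mathcal K$ and on the exponents $q,q_1,q_2,q_3$ below.

\subsection{Landau levels and form factors}

We recall the standard description of $H_0$. The two components of $D$ form a canonical pair, and so do those of $i\nabla-\bA$. The two pairs commute. This identifies $L^2(\R^2)$ with a tensor product of two oscillators, with orthonormal basis $(\Phi_{k,j})_{k,j\ge0}$ and $H_0\Phi_{k,j}=(2k+1)\Phi_{k,j}$. Plane waves factorise as $e^{ip\cdot x}=W(p)\otimes\widetilde W(p)$, where both factors are Weyl operators displacing by $|p|$. One has
\begin{gather}
\sum_j|\Phi_{k,j}(x)|^2=\frac1{2\pi},\qquad\sum_j(2j+1)|\Phi_{k,j}(x)|^2=\frac{2k+1+|x|^2}{2\pi},\label{eq:diag}\\
\int|\Tr(B\widetilde W(p))|^2dp=2\pi\|B\|_2^2,\label{eq:moyal}\\
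G=\int g_\omega(a)e^{ia\cdot D}da,\qquad g_\omega(a)=\frac1{2\pi}\sum_k\frac{W_{kk}(a)}{2k+1-\omega}.\label{eq:green}
\end{gather}
From here on, the letter $B$ denotes an operator.

\begin{lemma}\label{lem:form}
The sum $\sum_{k,l}|W_{kl}(p)|^2/(d_kd_l)$ is at most $C$ for all $p$. It is at most $C(n+1)^{-1/20}$ when $|p|\ge(n+1)^{-1/4}$.
\end{lemma}

\begin{proof}
The matrix $(|W_{kl}|^2)$ is doubly stochastic, hence a contraction on $\ell^2$. This proves the first claim, so we may assume that $n$ is large. It also shows that the terms with $\max(|k-n|,|l-n|)>n/2$ contribute at most $Cn^{-1/2}$. It now suffices to prove that $|W_{k_0l}(p)|\le Cn^{-1/32}$ for all $k_0\ge n/2$, since the other terms then contribute at most $Cn^{-1/16}\log^2n$.

The column $(W_{kl})_k$ is a unit eigenvector of a displaced number operator. After changing the phases of its entries $\psi_k$, and with $\alpha=|p|/\sqrt2$, this reads
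\[
\alpha\big(\sqrt{k+1}\,\psi_{k+1}+\sqrt k\,\psi_{k-1}\big)+(k+\alpha^2-l)\psi_k=0 .
\]
Divide by $\alpha\sqrt{k_0}\ge cn^{1/4}$, and put $\delta=n^{-1/8}$. For $|k-k_0|\le2/\delta$, the coefficients differ by $O(\delta)$ from those of $\psi_{k+1}+\psi_{k-1}-b\psi_k$, for some real constant $b$.

Let $A$ be the adjacency operator of $\Z$, and let $\tilde\psi_k=(1-\delta|k-k_0|)_+\psi_k$. Then $\|(A-b-i\delta)\tilde\psi\|\le C\delta$. By Fourier inversion and the Cauchy--Schwarz inequality,
\[
|\psi_{k_0}|^2\le C\delta^2\int_0^{2\pi}\frac{dt}{(2\cos t-b)^2+\delta^2}\le C\delta^{1/2},
\]
uniformly in $b$. This is the required bound.
\end{proof}

\subsection{The matrix model}

Let $\eps=M^{-q_1}$, $N=\lceil M^{q_2}\rceil$ and $N'=\lceil M^{q_3}\rceil$, with fixed exponents $q_i\ge2$. Let $\Pi$ be the projection onto the span of the $\Phi_{k,j}$ with $k\le N$ and $j\le N'$. Put $V=\lambda\xi_\eps$, and define the self-energy map
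\[
\cS[B]=\E[VBV]=\frac{\lambda^2}{(2\pi)^2}\int|\hat\rho(\eps p)|^2e^{ip\cdot x}Be^{-ip\cdot x}dp .
\]
It multiplies the kernel of $B$ by $\lambda^2R_\eps(x-y)$. We need two bounds:
\begin{equation}\label{eq:S}
\|\cS[B]\|\le C\eps^{-2}\|B\|,\qquad\|\cS[B]\|\le\lambda^2\sup_xB(x,x)\quad\text{if }0\le B=\Pi B\Pi .
\end{equation}
The first is clear. For the second, put $u_y=\rho_\eps(\cdot-y)u$. Then
\[
\la\cS[B]u,u\ra=\lambda^2\int\la Bu_y,u_y\ra\,dy\le\lambda^2\sup_xB(x,x)\,\|\rho_\eps*|u|\|^2,
\]
and Young's inequality applies. Our version of the right-hand side of \eqref{eq:idea} is
\[
\widehat H=H_0-\omega+\Pi\big(V+\cS[\Pi G]\big)\Pi .
\]

We now state the results of \cite{BBvH23} that we use. Let $X=A_0+\sum_{i\ge1}\sg_iA_i$ be a finite sum, with Hermitian $d\times d$ matrices $A_i$ and independent standard Gaussians $\sg_i$. Let $X_\free=A_0\otimes1+\sum_{i\ge1}A_i\otimes(l_i+l_i^*)$. Here the $l_i$ are the creation operators on the full Fock space, so that $l_i^*l_j=\delta_{ij}$. Let $\E_\free$ be the partial expectation in the vacuum. Put
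\[
\sigma^2=\Big\|\sum_{i\ge1}A_i^2\Big\|,\qquad v^2=\sup_{\|B\|_2\le1}\sum_{i\ge1}|\Tr A_iB|^2,\qquad\tilde v=(\sigma v)^{1/2}.
\]
Lemma 2.5 and Theorems 2.1 and 2.8 of \cite{BBvH23} give $\|X_\free-A_0\otimes1\|\le2\sigma$ and, for $t,y>0$,
\begin{gather}
\P\Big(\spec X\subset\spec X_\free+C\tilde v\big((\log d)^{3/4}+t\big)[-1,1]\Big)\ge1-e^{-t^2},\label{eq:bbvh1}\\
\big\|\E(iy-X)^{-1}-\E_\free(iy-X_\free)^{-1}\big\|\le\tilde v^4y^{-5}.\label{eq:bbvh2}
\end{gather}
When $A_0$ is not Hermitian, we apply these to $\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$. This changes $\sigma$ and $v$ by at most a factor $2$.

\begin{proposition}\label{prop:matrix}
There are $\Gamma=C(1+\lambda^2\log M)$ and an event $\Omega$ of overwhelming probability on which $\widehat H$ is invertible and $\|\sT^{1/2}\widehat H^{-1}\sT^{1/2}\|\le\Gamma$. Moreover,
\[
\big\|\sT^{1/2}\big(\E[\un_\Omega\widehat H^{-1}]-G\big)\sT^{1/2}\big\|\le CM^{-c}.
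\]
\end{proposition}

\begin{proof}
The projection $\Pi$ commutes with $\widehat H$ and $\sT$, and $\widehat H=G^{-1}$ on its kernel. We may therefore work on the range of $\Pi$, whose dimension is polynomial in $M$.

\emph{Step 1: the free model.} Write $\Pi V\Pi=\sum\sg_iA_i$ and $\cW=\sum A_i\otimes l_i$. Then $\cW^*B\cW=\Pi\cS[B]\Pi$ for every matrix $B$. Consequently,
\[
\widehat H_\free=G^{-1}+\cW+\cW^*+\cW^*G\cW=(1+\cW^*G)\,G^{-1}\,(1+G\cW).
\]
By \eqref{eq:S}, \eqref{eq:diag} and \eqref{eq:stab},
\[
\|G\cW\|^2\le\frac{\lambda^2}{2\pi}\sum_k\frac1{|2k+1-\omega|^2}\le\varrho<1,\qquad
\|\sT^{1/2}G\cW\|^2\le C\lambda^2\sum_{k\le N}\frac1{d_k}\le C\lambda^2\log M .
\]
The same bounds hold with $G^*$ in place of $G$. So both outer factors are invertible. The operator
\[
\sT^{1/2}(1+G\cW)^{-1}\sT^{-1/2}=1-\sT^{1/2}G\cW(1+G\cW)^{-1}\sT^{-1/2}
\]
has norm at most $C(1+\lambda^2\log M)^{1/2}$, and the other factor is treated in the same way. Since $\cW^*$ annihilates the vacuum, we conclude that
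\begin{equation}\label{eq:freeinv}
\|\sT^{1/2}\widehat H_\free^{-1}\sT^{1/2}\|\le C(1+\lambda^2\log M),\qquad\E_\free\widehat H_\free^{-1}=G .
\end{equation}

\emph{Step 2: the parameters.} Split $V$ into two independent parts, with frequencies $|p|$ below and above $(n+1)^{-1/4}$. Accordingly write $\sT^{-1/2}\widehat H\sT^{-1/2}=X^{\rm lo}+X^{\rm hi}$, with the mean included in $X^{\rm hi}$. We bound $\sigma(X^{\rm lo})^2$ by the pointwise variance of the low-frequency field, and $\sigma(X^{\rm hi})^2$ by $\|\cS[\Pi\sT^{-1}]\|$. This gives
\[
\sigma(X^{\rm lo})^2\le C\lambda^2(n+1)^{-1/2},\qquad\sigma(X^{\rm hi})^2\le C\lambda^2\log M .
\]
To bound $v$, decompose a matrix $B$ into blocks $B_{lk}$ acting on the second oscillator. By the Cauchy--Schwarz inequality,
\[
\big|\Tr\big(e^{ip\cdot x}\sT^{-1/2}B\sT^{-1/2}\big)\big|^2\le\sum_{k,l}\frac{|W_{kl}(p)|^2}{d_kd_l}\;\sum_{k,l}\big|\Tr\big(B_{lk}\widetilde W(p)\big)\big|^2 .
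\]
The variance of $\Tr X^{\rm lo}B$ or $\Tr X^{\rm hi}B$ is the integral of the left-hand side against $\lambda^2(2\pi)^{-2}|\hat\rho(\eps p)|^2dp$ over the corresponding frequencies. Lemma \ref{lem:form} and \eqref{eq:moyal} therefore give
\[
v(X^{\rm lo})^2\le C\lambda^2,\qquad v(X^{\rm hi})^2\le C\lambda^2(n+1)^{-1/20}.
\]
For $0<a\le1$ one has $\lambda(n+1)^{-a}\le CM^{-a}$. Hence $\sigma(X^{\rm lo})$, $\tilde v(X^{\rm lo})$ and $\tilde v(X^{\rm hi})$ are all at most $M^{-1/90}$.

\emph{Step 3: conclusion.} We have $\|X^{\rm lo}_\free\|\le2M^{-1/90}$. By \eqref{eq:bbvh1} with $t=\log M$, we have $\|X^{\rm lo}\|\le M^{-1/100}$ with overwhelming probability. By \eqref{eq:freeinv}, $X^{\rm hi}_\free$ has an inverse of norm at most $C(1+\lambda^2\log M)$. By \eqref{eq:bbvh1} again, the same holds for $X^{\rm hi}$ with overwhelming probability, and then for $X^{\rm lo}+X^{\rm hi}$. This defines $\Omega$ and proves the first claim.

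For the second claim, apply \eqref{eq:bbvh2} to the Hermitisation of $X^{\rm hi}$ with $y=M^{-1/200}$. On $\Omega$, and also in the free model, removing $iy$ and restoring the low-frequency part changes the inverse by $O(y\Gamma^2)$. The complement of $\Omega$ contributes at most $\P(\Omega^c)/y$. The identity in \eqref{eq:freeinv} completes the proof.
\end{proof}

\subsection{Removing the cutoffs}

Let $\Lambda=\Lambda_{L_0}(0)$ and $\Lambda'=\Lambda_{L_0-2}(0)$.

\begin{proposition}\label{prop:transfer}
Given $q$, one can choose $q_1,q_2,q_3$ so that the following holds with overwhelming probability. Let $\eta\in\R$, and let $(H-E_\lambda(\omega)-i\eta)u=f$ in $\Lambda$, with $\|u\|_\Lambda+\|f\|_\Lambda\le1$. Then $u'=e^{h-h_\eps}u$ satisfies
\[
\|u'-u\|_\Lambda\le L_0^{-q},\qquad\|Du'\|_{\Lambda'}\le M^4 .
\]
Moreover, if $\varphi\in C_c^\infty(\Lambda')$ is real with $|\varphi|,|\nabla\varphi|\le1$, then
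\begin{equation}\label{eq:transfer}
(\widehat H-i\eta)\varphi u'=\varphi f+[H_0,\varphi]u'+r,\qquad\|\sT^{-1/2}r\|\le L_0^{-q}(1+|\eta|).
\end{equation}
\end{proposition}

\begin{proof}
We choose $q_1$, $q_2$, $q_3$ in this order, each large in terms of the previous ones. The following bounds hold with overwhelming probability.
\begin{itemize}
\item On $\Lambda$, any fixed power of $\Theta_x$, or of its mollified version, is at most $M^{1/2}$. The differences in \eqref{eq:noise} are at most $M^{1/2}\eps^{1/8}$. This follows from Markov's inequality.
\item On $\Lambda$, one has $|\nabla h_\eps|\le M$ and $|V|\le\eps^{-2}$. Indeed, these Gaussian fields have variances $O(\log M)$ and $O(\eps^{-2})$, and their derivatives have variances polynomial in $M$. A union bound over a polynomially fine grid suffices.
\item One has $\|V\Pi\|\le2\eps^{-2}$, because $\E\|V\un_{|V|>\eps^{-2}}\Pi\|_2^2\le Ce^{-c/\eps^2}\Tr\Pi$.
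\end{itemize}

\emph{Step 1: from $H$ to $H_\eps$.} Put $z=E_\lambda(\omega)+i\eta$ and $v=e^hu=e^{h_\eps}u'$. By \eqref{eq:cacc}, $\|Dv\|_{\Lambda'}+\|v\|_{\Lambda'}\le M^2$. The two bounds on $u'$ follow. For $w\in H^1$ with compact support in $\Lambda'$, put $\tilde w=e^{h_\eps}w$, so that $\|\tilde w\|_D\le M^2\|w\|_D$. We have
\[
\begin{split}
\la(H_\eps-z)u',w\ra&=\fa_\eps(v,\tilde w)-z\la e^{-2h_\eps}v,\tilde w\ra,\\
\la f,e^{h_\eps-h}w\ra&=\fa(v,\tilde w)-z\la e^{-2h}v,\tilde w\ra .
\end{split}
\]
Comparing coefficients gives
\[
|\la(H_\eps-z)u'-f,w\ra|\le M^7\eps^{1/8}(1+|\eta|)\|w\|_D .
\]
Now replace $w$ by $\varphi w$, with $w$ in the domain of $\sT^{1/2}$. For $q_1$ large, we obtain \eqref{eq:transfer} with $H_\eps-z$ in place of $\widehat H-i\eta$ and with half the error.

\emph{Step 2: from $H_\eps$ to $\widehat H$.} It remains to bound
\[
H_\eps-E_\lambda(\omega)-\widehat H=(V-\Pi V\Pi)+\lambda^2(c_\eps+m(\omega))-\Pi\cS[\Pi G]\Pi
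\]
on $w=\varphi u'$, which satisfies $\|w\|_D\le CM^4$.

Write $1-\Pi=\Pi_>+\Pi'$, with $\Pi_>=\sum_{k>N}\Pi_k$. By \eqref{eq:diag},
\[
\|\Pi'\un_\Lambda\|_2^2\le CL_0^2N(N+L_0^2)/N'\le1/N
\]
for $q_3$ large. So every $w$ supported in $\Lambda$ satisfies
\begin{equation}\label{eq:trunc}
\|(1-\Pi)w\|\le CN^{-1/2}\|w\|_D,\qquad\|\sT^{-1/2}(1-\Pi)w\|\le CN^{-1/2}\|w\| .
\end{equation}
Since $V-\Pi V\Pi=(1-\Pi)V+\Pi V(1-\Pi)$, we get
\[
\|\sT^{-1/2}(V-\Pi V\Pi)w\|\le C\eps^{-2}N^{-1/2}\|w\|_D .
\]
By the first bound in \eqref{eq:S}, the same quantity bounds the norm of
\[
\cS[G]w-\cS[\Pi G]\Pi w=\cS[\Pi G](1-\Pi)w+\cS[G\Pi_>]w+\cS[G\Pi'\un_\Lambda]w .
\]

Finally, \eqref{eq:green} gives $\cS[G]=\lambda^2\int R_\eps(a)g_\omega(a)e^{ia\cdot D}da$. One has $|W_{kk}(a)-1|\le C|a|\sqrt{k+1}$, and the $k$-th term of the series in \eqref{eq:m} is $O(M^2(k+1)^{-2})$. Therefore
\[
|g_\omega(a)-g_{-1}(a)-m(\omega)|\le CM^2|a| .
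\]
Together with $\|(e^{ia\cdot D}-1)w\|\le|a|\,\|Dw\|$ and the definition of $c_\eps$, this gives
\[
\|\cS[G]w-\lambda^2(c_\eps+m(\omega))w\|\le CM^2\eps\|w\|_D .
\]
The projection $\Pi$ remaining on the left is removed by \eqref{eq:trunc}. Altogether, the error in the norm $\|\sT^{-1/2}\cdot\|$ is at most $CM^6(\eps+\eps^{-2}N^{-1/2})$. This is less than $L_0^{-q}/2$ for $q_1$ and then $q_2$ large.
\end{proof}

\subsection{Proof of the local estimate, Theorem \ref{thm5}}\label{sec:proof5}

Write $E=E_\lambda(\omega)$ with $\omega$ real, so that $\widehat H$ is self-adjoint. Normalise $\|u\|_\Lambda+\|f\|_\Lambda=1$. If $|\eta|>L_0^{q+1}$, the claim follows from \eqref{eq:cacc}. Otherwise apply Proposition \ref{prop:transfer} with $3q+4$ in place of $q$. Proposition \ref{prop:matrix}, the bound $\|\widehat H(\widehat H-i\eta)^{-1}\|\le1$ and the resolvent identity give
\[
\|\sT^{1/2}(\widehat H-i\eta)^{-1}\|\le\Gamma,\qquad\|\sT^{1/2}(\widehat H-i\eta)^{-1}\sT^{1/2}\|\le\Gamma+|\eta|\Gamma^2 .
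\]

Let $\varphi_0\in C_c^\infty(\Lambda')$ take values in $[0,1]$, equal $1$ for $|x|\le L_0/2$, and have first and second derivatives of size $O(1/L_0)$. Take $\varphi=e^{-\mu\la x\ra}\varphi_0$ and $w=\varphi u'$. Since $[H_0,\varphi]=2i\nabla\varphi\cdot D-\Delta\varphi$,
\[
\|[H_0,\varphi]u'\|\le C\mu\|w\|_D+CM^4e^{-\mu L_0/2}.
\]
The last term is smaller than any power of $L_0^{-1}$. So \eqref{eq:transfer} yields
\[
\|\sT^{1/2}w\|\le\Gamma\|\varphi f\|+C\Gamma\mu\sqrt{n+1}\,\|\sT^{1/2}w\|+L_0^{-q-1}.
\]
If the constant in the definition of $\mu$ is large enough, the middle term can be absorbed into the left-hand side. Since $\|\chi_0u\|\le C\|w\|+\|u-u'\|_\Lambda$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{thm4}}

\emph{The limiting law.} The right-hand side of \eqref{eq:scba} maps the half-plane $\{\Im\theta>\frac12\Im\zeta\}$ holomorphically into a compact subset of itself. It thus has a unique fixed point there. Every solution in the upper half-plane has $\Im\theta\ge\Im\zeta$, so $\theta(\zeta)$ is well defined. Taking imaginary parts in \eqref{eq:scba} gives
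\begin{equation}\label{eq:imag}
\frac{\lambda^2}{2\pi}\sum_{k\in\Z}\frac1{|2k+1-\theta|^2}=1-\frac{\Im\zeta}{\Im\theta}<1 .
\end{equation}
In particular, $\theta$ stays away from the poles of the tangent. So $\frac14\Im\tan\frac{\pi\theta}2=\lambda^{-2}\Im(\theta-\zeta)$ is a bounded harmonic function of $\zeta$, equal to $\int\Im(E-\zeta)^{-1}\nu_\lambda(E)\,dE$.

For real $\theta$, the left-hand side of \eqref{eq:imag} equals $\frac{\pi\lambda^2}8\cos^{-2}\frac{\pi\theta}2$. If $\lambda^2>8/\pi$, this exceeds $1$ everywhere, so $\Im\theta(\zeta)$ is bounded below. Now let $\lambda^2<8/\pi$. Every real limit point of $\theta(\zeta)$ lies in $[-\theta_\lambda,\theta_\lambda]+2\Z$, so $\nu_\lambda$ can vanish only on $[-w_\lambda,w_\lambda]+2\Z$. Conversely, $\theta-\frac{\lambda^2}4\tan\frac{\pi\theta}2$ has positive derivative on $(-\theta_\lambda,\theta_\lambda)+2\Z$. Its local inverse preserves the upper half-plane and hence equals $\theta(\zeta)$. So $\nu_\lambda$ does vanish on $(-w_\lambda,w_\lambda)+2\Z$.

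\emph{Reduction to finite rank.} From now on $\lambda$ is fixed, so $M\asymp n$. Let $Q$ be the spectral projection onto $[0,n^6]$ of the Neumann realisation of $D^2$ on $\Lambda_0(0)$. Its rank is $O(n^6)$. Define $\cN^Q(J)=\E\Tr Q\un_J(H)$.

Let $J$ be a fixed bounded interval, let $(\psi_i)$ be an orthonormal basis of the range of $\un_{e_n+J}(H)$, and put $\delta=n^{-8}$. Then
\[
\|(\chi_0-Q)\psi_i\|\le\|\chi_0(1-e^{h-h_\delta})\psi_i\|+n^{-3}\|\chi_0D(e^{h-h_\delta}\psi_i)\| .
\]
Square, sum over $i$ and take expectations. We use \eqref{eq:noise}, Lemma \ref{lem:wegner} and the bound $|\nabla h_\delta|\le C\delta^{-1/4}\|h\|_{\mathcal C^{3/4}(\Lambda_2(0))}$ on the cell. The result is
\[
0\le(\cN-\cN^Q)(e_n+J)\le C\delta^{1/4}n+Cn^{-6}(n^2+\delta^{-1/2}n)\le C/n .
\]
It therefore suffices to prove the convergence of $\cN^Q(e_n+\cdot)$.

\emph{Convergence.} Fix $\zeta$ and put $\omega=2n+\theta(\zeta)$. By \eqref{eq:imag}, condition \eqref{eq:stab} holds with $\lambda_1=\lambda$ and $\mathcal K=\{\theta(\zeta)\}$. By \eqref{eq:m}, $z_n:=E_\lambda(\omega)=e_n+\zeta+o(1)$.

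Apply \eqref{eq:transfer} with $q=1$, $\eta=0$, $\varphi=\varphi_0$ and $u=(H-z_n)^{-1}f$, where $f=\chi_0f$. The commutator term is $O(M^4/L_0)$. So with overwhelming probability,
\[
\big\|\chi_0\big((H-z_n)^{-1}-\widehat H^{-1}\big)\chi_0\big\|\le M^{-90}.
\]
Also $\|\sT^{-1/2}Q\|_2^2\le C\log n$: use \eqref{eq:diag} for the levels $k\le n^6$, and the rank of $Q$ for the others. Proposition \ref{prop:matrix} now gives
\[
\E\Tr Q(H-z_n)^{-1}=\Tr QG+o(1).
\]
Since $\|\chi_0D\Pi_k\|_2^2=(2k+1)/2\pi$, we have $0\le\frac1{2\pi}-\Tr Q\Pi_k\le C\min(1,(k+1)n^{-6})$. By dominated convergence,
\[
\Im\Tr QG\longrightarrow\frac1{2\pi}\sum_{k\in\Z}\Im\frac1{2k+1-\theta(\zeta)}=\frac14\Im\tan\frac{\pi\theta(\zeta)}2 .
\]
Harnack's inequality allows us to replace $z_n$ by $e_n+\zeta$ in the imaginary part. Thus the Poisson integrals of $\cN^Q(e_n+\cdot)$ converge pointwise to that of $\nu_\lambda$. This implies vague convergence. \qed

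\section{Generalisations and open questions}\label{sec:open}

\paragraph{Other magnetic fields.}
The proofs of Lemma \ref{lem:local} and Proposition \ref{prop:sa} use nothing about $\bA$ except local boundedness. They therefore construct the operator on $\R^2$ for every vector potential considered in \cite{Hsu25}, with no growth condition.

\paragraph{Beyond the threshold.}
For $\lambda^2\ge8/\pi$ we have proved only Theorems \ref{thm1} and \ref{thm4}. Khmelnitskii \cite{Khm84} and Laughlin \cite{Lau84} predicted that the delocalised energies survive in an arbitrarily weak field and move upwards as the field decreases. By Theorem \ref{thm4}, a proof at high energy cannot rest on a small density of states. Without magnetic field, pure point spectrum at all energies has recently been announced for the lattice Anderson model in dimension two \cite{OAI26}. That argument uses the symmetry of scattering matrices, which a magnetic field destroys.

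\paragraph{Inside the bands.}
Theorem \ref{thm3} gives at least one delocalised energy between consecutive plateaus. Exactly one is expected. Its uniqueness, and the spectral type of $H$ between the intervals $I_n$, remain open.

\end{document}
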